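\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{ha}{Harmonic Analysis Result}
\newtheorem{ep}{Euler Product Result}
\newtheorem{probres}{Probability Result}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jt}{\langle t\rangle}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\title[Almost sure bounds for randomly twisted divisor sums]{Sharp almost sure bounds for divisor sums twisted by a random multiplicative function}
\author{Claude}
\date{Autonomous unpublished manuscript}

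\begin{document}

\begin{abstract}
We determine the almost sure size of $\sum_{n\le x}d_\alpha(n)f(n)$ for every $\alpha>1$, where $f$ is a Steinhaus random multiplicative function. The answer is an exact integral test, with a phase transition at $\alpha=2$. It holds for a general class of multiplicative weights, including those of the Dirichlet, Piltz and Gauss circle problems.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Steinhaus random multiplicative function} is a completely multiplicative function $f$ whose values at the primes are independent and uniform on the unit circle. It models a random Dirichlet character, or the function $n^{it}$ at a random height. We study the sums
\[ S(x)=\sum_{n\le x}g(n)f(n), \]
where $g$ is a fixed multiplicative function of divisor type. We assume, as in \cite{GHS}, that for some constant $B$ and all primes $p$,
\begin{equation}\label{H1}
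\sum_{k\ge0}g(p^k)z^k=\exp\Bigl(\sum_{k\ge1}\frac{c(p^k)}{k}z^k\Bigr),\qquad |c(p^k)|\le B.
\end{equation}
We also assume that, for some $\alpha>0$ and every $C>0$,
\begin{equation}\label{H2}
\sum_{p\le x}|g(p)|^2\log p=\alpha^2x+O_C\bigl(x(\log x)^{-C}\bigr).
\end{equation}
The main example is the divisor function $d_\alpha$, with Dirichlet series $\zeta(s)^\alpha$. Others are the ideal counting function of a Galois number field of degree $k$, with $\alpha=\sqrt k$, and in particular $r(n)/4$, where $r(n)$ counts representations as a sum of two squares. We write $\log_k$ for the logarithm iterated $k$ times.

The value $\alpha=1$ is critical. For $g=1$, Harper \cite{HarperLow} proved that $\E|S(x)|\asymp\sqrt x(\log_2x)^{-1/4}$. In the supercritical range $\alpha>1$, the typical size falls below the root mean square $\sqrt x(\log x)^{(\alpha^2-1)/2}$ by a power of $\log x$. Gerspach \cite{Gerspach} found this power for the low moments of $\sum_{n\le x}d_\alpha(n)f(n)/\sqrt n$, and showed that it changes form at $\alpha=2$. For $g=d_\alpha$ with $1<\alpha<2$, Hamdan \cite{Hamdan} recently proved moment bounds showing that, at any given $x$, the sum $S(x)$ is typically at most of order
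\begin{equation}\label{typical}
\sqrt x\,(\log x)^{\alpha-1}(\log_2x)^{-3\alpha/4}.
\end{equation}

Such results do not say how large $S(x)$ becomes when $f$ is fixed and $x$ varies. To our knowledge this almost sure problem has not been resolved for any $\alpha>1$, even at the level of the power of $\log x$. We resolve it for all $\alpha>1$. Given a non-decreasing function $\psi:[1,\infty)\to[1,\infty)$, put
\[
\Phi(v)=\begin{cases}
e^{(\alpha-1)v}\,v^{-\alpha/4}\,\psi(v)^{\alpha/2},&1<\alpha<2,\\
e^{v}\,v^{1/2}\,\psi(v),&\alpha=2,\\
e^{\alpha^2v/4}\,v\,\psi(v),&\alpha>2.
\end{cases}
\]

\begin{theorem}[Upper bound]\label{T1}
Let $g$ satisfy \eqref{H1} and \eqref{H2} with $\alpha>1$. If $\sum_n1/(n\psi(n))<\infty$, then almost surely
\[ S(x)=o\bigl(\sqrt x\,\Phi(\log_2x)\bigr). \]
\end{theorem}

\begin{theorem}[Lower bound]\label{T2}
Let $g$ satisfy \eqref{H1} and \eqref{H2} with $\alpha>1$. If $\sum_n1/(n\psi(n))=\infty$, then almost surely
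\[ \limsup_{x\to\infty}\frac{|S(x)|}{\sqrt x\,\Phi(\log_2x)}=\infty. \]
\end{theorem}

For example, each of the following bounds holds almost surely for every $\varepsilon>0$, and fails almost surely for $\varepsilon=0$:
\begin{align*}
\sum_{n\le x}r(n)f(n)&\ll\sqrt x\,(\log x)^{\sqrt2-1}(\log_2x)^{-\sqrt2/4}(\log_3x)^{1/\sqrt2+\varepsilon},\\
\sum_{n\le x}d_2(n)f(n)&\ll\sqrt x\,(\log x)(\log_2x)^{1/2}(\log_3x)^{1+\varepsilon},\\
\sum_{n\le x}d_k(n)f(n)&\ll\sqrt x\,(\log x)^{k^2/4}(\log_2x)(\log_3x)^{1+\varepsilon}\qquad(k\ge3).
\end{align*}

Earlier work on almost sure bounds has centred on sums without an arithmetic weight. After Hal\'asz \cite{Halasz}, Lau, Tenenbaum and Wu \cite{LTW} and Caich \cite{Caich}, the bound $\sqrt x(\log_2x)^{1/4+\varepsilon}$ for $g=1$ was proved by Durkan and Pearce-Crump \cite{DPC} and by Verreault \cite{Verreault}. It matches a lower bound of Harper \cite{HarperAS}. See \cite{Atherfold,GouXu} for related real-valued models. For $\sum_{n\le x}f(n)/\sqrt n$, Hardy \cite{Hardy} obtained sharp bounds by showing that the fluctuations follow the Euler product at the central point.

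When $g=1$, the largest values exceed the typical ones by about $(\log_2x)^{1/2}$, as in the law of the iterated logarithm. That rule fails here: for $1<\alpha<2$ they exceed \eqref{typical} by about $(\log_2x)^{\alpha/2}$. They come from a single unusually high peak of the Euler product on the line $1/2+it$. We find such peaks at bounded $t$ if $\alpha<2$, at $\log t\asymp\sqrt{\log_2x}$ if $\alpha=2$, and at $\log t\asymp\log_2x$ if $\alpha>2$. The importance of large $t$ was observed by Gerspach \cite{Gerspach}. For $\alpha<2$, our results on the peaks (Propositions \ref{Pbarrier} and \ref{Phit}) are an analogue of Hu's integral test \cite{Hu} for the minimum of a branching random walk, which refines work of A\"id\'ekon and Shi \cite{AS}. Barriers and changes of measure are standard in that subject, and are applied to Euler products in \cite{HarperLow,Hamdan}.

\subsection{Outline of the proof of Theorem \ref{T1}}
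As in \cite{LTW,Hardy}, we discard short intervals and reveal the primes in blocks. The contribution of one block is a Fourier integral of an Euler product, and we need its supremum. For $\alpha>2$ the triangle inequality and Doob's inequality suffice.

For $\alpha\le2$ we must find cancellation without losing more than a constant factor. We show that frequencies in an interval of length $e^r/\log x$ contribute at most $r^{1-1/\rho}$ times a normalised $L^\rho$ norm of the Euler product, for $1\le\rho\le2$. We then show that almost surely, at every large scale, all but a negligible amount of the $L^\rho$ mass lies in boundedly many short intervals. Within each of these the mass is concentrated near its median, strongly enough to absorb the factor $r^{1-1/\rho}$.

\subsection{Outline of the proof of Theorem \ref{T2}}
We stop the Euler product separately at each $t$, when it first reaches the required height. A second moment bound for the stopped mass shows that this height is reached infinitely often with positive probability. The three lines theorem moves the peak to the right of the critical line, and the zero-one law raises the probability to one. The Mellin transform then converts large values of the Euler product into large values of $S$, as in \cite{Halasz,Hardy}.

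\section{Upper bound}

\subsection{Notation and changes of measure}
Implied constants may depend on $g$, $\psi$ and any parameter declared fixed. In almost sure statements they may also depend on $f$. Write $\jt=|1/2+it|$, and set
\[
(\gamma,\beta,b)=\begin{cases}(2/\alpha,\ \alpha,\ -1/2),&1<\alpha<2,\\ (1,\ 2,\ 1/2),&\alpha=2,\\ (1,\ 1+\alpha^2/4,\ 1),&\alpha>2.\end{cases}
\]
With $\phi(v)=v^b\psi(v)$, we have
\begin{equation}\label{params}
\Phi(v)=e^{(\beta-1)v}\phi(v)^{1/\gamma},\qquad \gamma\beta=1+\frac{\gamma^2\alpha^2}4.
\end{equation}
The number $\nu=\gamma\alpha^2/2-\beta$ is zero for $\alpha\le2$ and positive for $\alpha>2$.

Let $L_n=De^n$ and $y_n=e^{L_n}$, where $D\ge10$ is a constant. The blocks of primes are $\cP_1=\{p\le y_1\}$ and $\cP_n=\{y_{n-1}<p\le y_n\}$ for $n\ge2$. Partial summation in \eqref{H2} gives, for $j\ge2$, real $h\neq0$ and fixed $C$,
\begin{equation}\label{primes}
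\sum_{p\in\cP_j}\frac{|g(p)|^2}{p}=\alpha^2+O\Bigl(\frac1{L_j}\Bigr),\qquad
\sum_{p\in\cP_j}\frac{|g(p)|^2}{p^{1+ih}}\ll\frac1{|h|e^j}+\frac{1+|h|}{e^{Cj}}.
\end{equation}
We fix $D$ so large that the first sum is at least $1$ for all $j\ge1$.

Let $\F_n$ be the $\sigma$-algebra generated by $(f(p))_{p\le y_n}$. Put $F_0=1$ and, for $n\ge1$,
\[
F_n(z)=\prod_{p\le y_n}\sum_{k\ge0}\frac{g(p^k)f(p)^k}{p^{k(1/2+z)}},\qquad
Y_n(z)=\frac{|F_n(z)|}{|1/2+z|\,e^n\Phi(n)}.
\]
Thus the critical line is $z=it$. Let $\ell_p(z)$ be the logarithm of the modulus of the factor at $p$, and put
\[ U_j(t)=\beta j-\log|F_j(it)|,\qquad\text{so that}\qquad Y_j(it)=\frac{e^{-U_j(t)}}{\jt\,\phi(j)^{1/\gamma}}. \]
The joint law of the functions $F_j$ is invariant under vertical translations.

We call real random variables $\xi_j$ \emph{regular} if they are independent and satisfy $\var\xi_j\gg1$ and $\E e^{|\xi_j|}\ll1$ uniformly. The following calculation is standard; compare \cite{HarperLow}.

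\begin{ep}\label{EP}
Fix real numbers $\lambda_1,\dots,\lambda_k$, let $|\Re z_m|\le2/L_n$ for $m\le k$, and let $\cP$ be a union of some of the first $n$ blocks. Put
\[ w_p=\sum_m\lambda_mp^{-z_m},\qquad \Pi=\exp\Bigl(\sum_{p\in\cP}\sum_m\lambda_m\ell_p(z_m)\Bigr). \]
Then $\E\Pi\asymp\exp\bigl(\sum_{p\in\cP}|g(p)w_p|^2/(4p)\bigr)$. Under the measure $Q$ with density $\Pi/\E\Pi$ the $f(p)$ are independent, and for $p\in\cP$ and real $t,t'$,
\begin{align*}
\E_Q\ell_p(it)&=\frac{|g(p)|^2}{2p}\Re(w_pp^{it})+O(p^{-3/2}),\\
\cov_Q(\ell_p(it),\ell_p(it'))&=\frac{|g(p)|^2}{2p}\cos((t-t')\log p)+O(p^{-3/2}).
\end{align*}
The steps of $U_j(t)$ are regular under $Q$.
\end{ep}

\begin{proof}
By \eqref{H1}, $\ell_p(z)$ has mean zero and equals $\Re(g(p)f(p)p^{-1/2-z})+O(1/p)$ in the range considered. Expand each factor of $\Pi$ to second order and use $\E[\Re(uf(p))\Re(vf(p))]=\frac12\Re(u\bar v)$. This gives the three estimates. The density at each prime is $\asymp1$, so $\var_Q\ell_p(it)\gg|g(p)|^2/p$. The first estimate, applied to one block with one extra point, bounds the exponential moments of the steps.
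\end{proof}

For the rest of this section we assume that $\sum1/(n\psi(n))<\infty$. On the integers we may replace $\psi$ by the smaller non-decreasing function $\psi^*(n)=\min_{m\le n}\psi(m)\sqrt{n/m}$. The series still converges, because $1/\psi^*(n)\le n^{-1/2}\sum_{m\le n}m^{-1/2}/\psi(m)$. We therefore assume that $\psi(n)/\sqrt n$ is non-increasing. In particular,
\begin{equation}\label{reg}
\phi(j)\asymp\phi(n)\ \text{ for } j\asymp n,\qquad\text{and}\qquad \phi(n)\ll1\ \text{ if }\alpha<2.
\end{equation}

\subsection{Reduction to one block of primes}
We begin with a version of \cite[Lemma 2.3]{LTW}; see \cite{Hardy} for the Steinhaus case with $g=1$.

\begin{lemma}\label{Lshort}
For a sufficiently large constant $A_0$, almost surely $S(x)-S(x')\ll\sqrt x$ whenever $x$ is large and $|x-x'|\ll x(\log x)^{-A_0}$.
\end{lemma}

\begin{proof}
Let $0\le u<v\le4X$ be integers. Orthogonality, Cauchy--Schwarz and H\"older's inequality, with $|g|\le d_B$, give
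\[ \E|S(v)-S(u)|^4\le\Bigl(\sum_{u<m\le v}|g(m)|^2d_2(m)\Bigr)^2\ll(v-u)^{3/2}X^{1/2}(\log X)^C. \]
Let $h\asymp X(\log X)^{-A_0}$ be a power of two. By dyadic decomposition, the oscillation of $S$ on an interval of length $h$ has $L^4$ norm
\[ \ll\sum_{2^j\le h}\bigl(h2^{-j}\cdot2^{3j/2}X^{1/2}(\log X)^C\bigr)^{1/4}\ll\bigl(h^{3/2}X^{1/2}(\log X)^C\bigr)^{1/4}. \]
Cover $[X/2,3X]$ by $O(X/h)$ such intervals. The probability that some oscillation exceeds $\sqrt X$ is $\ll(h/X)^{1/2}(\log X)^C$. For $A_0=2C+4$ this is summable over powers of two $X$.
\end{proof}

Put $\varepsilon_0=2(\beta-1)/\alpha^2\in(0,1/2]$, $A=(A_0+\alpha^2/4)/\varepsilon_0$ and $T_n=e^{An}$. Define
\[ \Delta_n(u)=\frac1{2\pi}\int_{-T_n}^{T_n}\frac{F_{n+1}(it)-F_n(it)}{1/2+it}\,e^{itu}\,dt\qquad(u\in\R). \]

\begin{proposition}\label{Pblock}
Almost surely $\|\Delta_n\|_\infty=o(\Phi(n))$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}, given Proposition \ref{Pblock}]
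Let $x=e^u$, $n=\lfloor\log u\rfloor$ and $H=e^{A_0n}$. Since $x\le y_n$, Mellin inversion gives
\[ \frac H{\sqrt x}\int_0^{1/H}S(xe^{-v})\,dv=\frac1{2\pi}\int_\R\frac{F_n(it)\chi_n(t)}{1/2+it}e^{itu}\,dt, \]
where $\chi_n(t)=H\int_0^{1/H}e^{-(1/2+it)v}dv\ll\min(1,H/\jt)$. By Lemma \ref{Lshort}, the left side is $S(x)/\sqrt x+O(1)$.

Let $n_0=\lceil\varepsilon_0n\rceil$ and write $F_n=F_{n_0}+\sum_{n_0\le j<n}(F_{j+1}-F_j)$. The range $|t|\le T_j$ of the $j$th term contributes $H\int_0^{1/H}e^{-v/2}\Delta_j(u-v)\,dv$. Everything else is bounded by
\[ \int_\R\frac{|F_{n_0}(it)\chi_n(t)|}{\jt}\,dt+\sum_{j\le n}\int_{|t|>T_{n_0}}\frac{|F_j(it)\chi_n(t)|}{\jt}\,dt. \]
This depends on $x$ only through $n$. Since $\E|F_j(it)|\asymp e^{\alpha^2j/4}$, its expectation is $\ll ne^{(\beta-1)n/2}$, so it is almost surely $o(\Phi(n))$. Therefore
\[ |S(x)|/\sqrt x\le\sum_{n_0\le j<n}\|\Delta_j\|_\infty+o(\Phi(n)). \]
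The theorem follows because $\sum_{j\le n}\Phi(j)\ll\Phi(n)\ll\Phi(\log_2x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pblock} for $\alpha>2$]
Let $N$ be a power of two. The sequence
\[ \frac1{\E|F_n(0)|}\int_{|t|\le T_{2N}}\frac{|F_n(it)|}{\jt}\,dt\qquad(n\ge1) \]
is a non-negative martingale with mean $O(N)$. For fixed $\varepsilon>0$, Doob's inequality shows that it ever exceeds $\varepsilon N\psi(N)$ with probability $O(1/\psi(N))$. This is summable over powers of two. So almost surely, for large $N$ and $N\le n<2N$, we have $\|\Delta_n\|_\infty\le C\varepsilon\Phi(n)$, with $C$ independent of $\varepsilon$.
\end{proof}

The case $\alpha\le2$ takes the rest of the section. The next two subsections hold for all $\alpha>1$, and are also used for the lower bound.

\subsection{Cancellation within a block}

\begin{probres}[Maurey--Pisier inequality, {\cite[Theorem 2.2]{Pisier}}]\label{MP}
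Let $\Psi$ be a bounded $C^1$ map with bounded derivative from $\R^d$ to a Banach space. Let $x,x'$ be independent standard Gaussian vectors in $\R^d$. For $q\ge1$,
\[ \E\|\Psi(x)-\E\Psi(x)\|^q\le(\pi/2)^q\,\E\Bigl\|\sum_{m\le d}x'_m\,\partial_m\Psi(x)\Bigr\|^q. \]
\end{probres}

Part (a) of the next lemma is an inequality of Salem--Zygmund type.

\begin{lemma}\label{Lblock}
Fix $C\ge1$ and $q\ge2$. Let $G(t)=F_{n+1}(it)/F_n(it)$, and let $I$ be an interval of length at most $e^{r-n}$, where $1\le r\le Cn$.

\emph{(a)} For $1\le\rho\le2$ and deterministic $a\in L^\rho(I)$,
\[ \Bigl(\E\sup_{u\in\R}\Bigl|\int_Ia(t)(G(t)-1)e^{itu}\,dt\Bigr|^q\Bigr)^{1/q}\ll(re^{-n})^{1-1/\rho}\|a\|_\rho. \]

\emph{(b)} Let $\Theta(t,x)$ be real, measurable and $C^1$ in $x$, with $\Theta$ and $\partial_x\Theta$ bounded on bounded sets. Then
\[ \var\int_I\Theta(t,\log|G(t)|)\,dt\ll e^{-n}\int_I\E\bigl|\partial_x\Theta(t,\log|G(t)|)\bigr|^2dt. \]
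\end{lemma}

\begin{proof}
We may assume that $n$ is large. Sums over $p$ are over $\cP_{n+1}$. Write $f(p)=e^{i\theta_p}$ and
\[ h_p(t)=\partial_{\theta_p}\log G(t)=ig(p)f(p)p^{-1/2-it}+O(1/p). \]
We claim that for all $a\in L^2(I)$ and all values of the $\theta_p$,
\begin{equation}\label{LS}
\sum_p\Bigl|\int_Ia(t)h_p(t)\,dt\Bigr|^2\ll e^{-n}\|a\|_2^2.
\end{equation}
The terms $O(1/p)$ contribute $O(|I|\,\|a\|_2^2/y_n)$, which is acceptable. It remains to bound $\sum_p|\hat a(\log p)|^2/p$, where $\hat a(v)=\int_Ia(t)e^{-itv}dt$. Here we may translate $I$ into $[-T,T]$, with $T=e^{Cn}$. We use the Sobolev--Gallagher inequality
\[ |\hat a(v)|^2\ll\int_v^{v+1/T}\bigl(T|\hat a|^2+T^{-1}|\hat a'|^2\bigr). \]
By Brun--Titchmarsh, the sum of $1/p$ over those $p$ with $\log p$ in an interval of length $1/T$ is $O(e^{-n}/T)$. Plancherel's theorem now gives \eqref{LS}.

Part (b) follows from \eqref{LS} and the Poincar\'e inequality $\var\Psi\le\sum_p\E|\partial_{\theta_p}\Psi|^2$ on the torus.

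For (a), note that $\E G(t)=1$ and $\E|G(t)|^q\ll1$. The case $\rho=1$ follows from Minkowski's inequality, so by interpolation it suffices to treat $\rho=2$. Write $\theta_p=2\pi\mathcal N(x_p)$, where the $x_p$ are independent standard Gaussians with distribution function $\mathcal N$. By Probability Result \ref{MP} in the space $C_0(\R)$, it suffices to bound $\E\|Z\|_\infty^q$, where
\[ Z(u)=2\pi\sum_px_p'\,\mathcal N'(x_p)\int_Ia(t)G(t)h_p(t)e^{itu}\,dt. \]
Let $\E'$ denote expectation in $x'$ alone, and put $\sigma^2=e^{-n}\|aG\|_2^2$. Then \eqref{LS} gives $\E'|Z(u)|^2\ll\sigma^2$, and Plancherel's theorem gives $\int_\R\E'|Z(u)|^2du\ll e^n\sigma^2$. As $Z(u)$ is Gaussian in $x'$, it follows that
\[ \E'\|Z\|_m^m\le e^n(C'm\sigma^2)^{m/2}\qquad(m\ge2). \]
The spectrum of $Z$ lies in $I$. Convolution with a de la Vall\'ee Poussin kernel therefore gives $\|Z\|_\infty\ll e^{(r-n)/m}\|Z\|_m$, uniformly in $m$. Taking $m=r+q$, we obtain $\E'\|Z\|_\infty^q\ll(\sqrt r\sigma)^q$. Finally $\E\|aG\|_2^q\ll\|a\|_2^q$ by Minkowski's inequality.
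\end{proof}

\subsection{An almost sure barrier for the Euler product}
We need the usual ballot estimates. We include a proof because our steps are not identically distributed.

\begin{probres}\label{walk}
Let $U_j=\xi_1+\dots+\xi_j$ have regular steps, let $x,h\ge0$, and let $\tau=\min\{j:x+U_j<0\}$.

\emph{(a)} If $\E(U_l-U_j)\le O(1)$ for all $l>j$, then for fixed $\lambda>0$,
\[ \sum_{j\ge0}\E\bigl[e^{-\lambda(x+U_j)};\,\tau>j\bigr]\ll1. \]

\emph{(b)} If $|\E U_j|\ll1$ for all $j$, then $\p(\tau>n)\ll(1+x)/\sqrt n$. Moreover, for any interval $I$ of length $1$,
\[ \p\Bigl(\tau>\frac n3,\ \max_{2n/3\le j\le n}(U_n-U_j)\le h,\ U_n\in I\Bigr)\ll\min\Bigl(1,\frac{1+x}{\sqrt n}\Bigr)\frac{1+h}n. \]
\end{probres}

\begin{proof}
A finite sequence of steps may be continued by independent standard Gaussians. Let $R\ge1$. Whenever $x+U_j\in[0,R]$, the Berry--Esseen theorem shows that the walk is negative after $O(R^2)$ further steps with probability at least $1/4$. So the expected number of visits to $[0,R]$ before $\tau$ is $O(R^2)$. This proves (a).

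For (b) we may centre the steps, increasing $x$ and $h$ by $O(1)$. Since $y^-\le e^{-y}$, part (a) gives
\[ \E[(x+U_\tau)^-;\,\tau<\infty]\ll\sum_j\E[e^{-(x+U_j)};\,\tau>j]\ll1. \]
Optional stopping then gives $\E[(x+U_n)^+\one_{\tau>n}]\le x+O(1)$. Both factors increase with the steps. By Harris's inequality the left side is at least $\E(x+U_n)^+\,\p(\tau>n)\gg\sqrt n\,\p(\tau>n)$, which proves the first bound.

Apply this bound to the first third of the steps, and to the last third reversed and negated. Given these steps, the sum of the remaining ones must lie in a prescribed unit interval. By Berry--Esseen this has probability $O(n^{-1/2})$.
\end{proof}

For $K\ge2$, define the event
\[ \B_n(t)=\{Y_j(it)\le K\text{ for all }1\le j\le n\}. \]

\begin{lemma}\label{Lone}
Fix $q>\gamma$. Uniformly for $n\ge1$, $K\ge2$ and $|\sigma|\le2/L_n$,
\begin{equation}\label{one}
e^n\int_\R\E\bigl[Y_n(\sigma+it)^q;\,\B_{n-1}(t)\bigr]\,dt\ll\frac{K^{q-\gamma}\log K}{n\psi(n)}.
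\end{equation}
Put $\delta=0$ if $\alpha<2$ and $\delta=1/2$ if $\alpha=2$. In these cases we also have
\begin{equation}\label{mass}
e^n\int_{|t|\le T_{4n}}\E\bigl[Y_n(it)^\gamma;\,\B_n(t)\bigr]\,dt\ll_Kn^\delta.
\end{equation}
\end{lemma}

\begin{proof}
For $n=1$, \eqref{one} is trivial. For $n>1$ we integrate out the last block, so it is enough to prove \eqref{one} with $\B_n(t)$ in place of $\B_{n-1}(t)$.

Let $Q$ have density proportional to $|F_n(\sigma)|^q|F_n(0)|^{\gamma-q}$. In Euler Product Result \ref{EP} we have $w_p=\gamma+O(\log p/L_n)$. By \eqref{params} and \eqref{primes}, the normalising constant is $\asymp e^{(\gamma\beta-1)n}$, and the $j$th step of $U_j=U_j(0)$ has mean $-\nu+O(e^{-j}+e^{j-n})$.

Put $x_j(t)=\log(K\jt\phi(j)^{1/\gamma})$. For integers $h\ge0$, let $E_h(t)$ be the event that
\[ x_j(t)+U_j\ge0\quad(1\le j\le n),\qquad x_n(t)+U_n\in[h,h+1). \]
By translation invariance, the quantity to be bounded is
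\begin{equation}\label{tilted}
\ll\frac{K^{q-\gamma}}{\phi(n)}\sum_{h\ge0}e^{-(q-\gamma)h}I_h,\qquad I_h=\int_\R\frac{Q(E_h(t))}{\jt^\gamma}\,dt.
\end{equation}
By \eqref{reg}, $E_h(t)$ implies the following event, which does not depend on $t$:
\begin{equation}\label{reverse}
U_n-U_j\le h+O(1)\qquad(2n/3\le j\le n).
\end{equation}

If $\alpha\ge2$ then $\gamma=1$. For each value of $U_n$, the integral of $1/\jt$ over the $t$ with $x_n(t)+U_n\in[h,h+1)$ is $O(1)$. So $I_h$ is bounded by a constant times the probability of \eqref{reverse}. This gives $I_h\ll1$ for $\alpha>2$. For $\alpha=2$ it gives $I_h\ll(1+h)n^{-1/2}$, by Probability Result \ref{walk}(b) for the reversed walk.

If $\alpha<2$, then \eqref{reg} shows that $E_h(t)$ also implies $U_j\ge-\log(K\jt)-O(1)$ for all $j\le n$. As $\gamma>1$, Probability Result \ref{walk}(b) gives $I_h\ll(1+h)n^{-3/2}\log K$. In all three cases \eqref{one} follows from \eqref{tilted}.

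For \eqref{mass}, repeat the calculation with $q=\gamma$ and $\sigma=0$. When $\alpha=2$, bounding the probability of the barrier event by $1$ gives $O(n/\phi(n))$. When $\alpha<2$, the first bound in Probability Result \ref{walk}(b) gives $O_K(n^{-1/2}/\phi(n))$.
\end{proof}

\begin{proposition}\label{Pbarrier}
If $\sum1/(n\psi(n))<\infty$, then almost surely
\[ \sup_{n\ge1}\ \sup_{|\Re z|\le1/L_n}Y_n(z)<\infty. \]
\end{proposition}

\begin{proof}
Passing to $\psi^*$ only increases $Y_n$, so we may use Lemma \ref{Lone}. Let $q=2\gamma$. Since $Y_n^q$ is subharmonic,
\[ \sup_{|\Re z|\le1/L_n}Y_n(z)^q\ll e^{2n}\int_{-2/L_n}^{2/L_n}\int_\R Y_n(\sigma+it)^q\,dt\,d\sigma. \]
If the supremum on the left first exceeds $K^q$ at time $n$, then $\B_{n-1}(t)$ holds for every $t$. By \eqref{one} and Markov's inequality, this has probability $\ll K^{-\gamma}\log K/(n\psi(n))$. Sum over $n$ and let $K\to\infty$.
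\end{proof}

\subsection{Bounding the interaction between peaks}
Now let $\alpha\le2$, so that $\nu=0$. Fix $K\ge2$, and fix exponents
\[ \gamma<\rho<2-\delta,\qquad 2\rho-2<\kappa<2. \]

\begin{probres}[Bentkus \cite{Bentkus}]\label{Bent}
Let $X_m$ be independent centred random vectors in $\R^d$ whose sum has invertible covariance matrix $\Sigma$. Let $Z$ be centred Gaussian with covariance $\Sigma$. For every convex Borel set $E$,
\[ \Bigl|\p\Bigl(\sum_mX_m\in E\Bigr)-\p(Z\in E)\Bigr|\ll d^{1/4}\sum_m\E|\Sigma^{-1/2}X_m|^3, \]
with an absolute implied constant.
\end{probres}

\begin{lemma}\label{Lmany}
Fix $k\ge1$ and $0<\varepsilon<1/2$. Let $n/4\le j<n$ and $r=n-j$. Let $t_1,\dots,t_k\in[-T_n,T_n]$ be at mutual distances at least $e^{-j}$, and put $v_m=\log(K/Y_j(it_m))$. On the event $\bigcap_m\B_j(t_m)$,
\[ \E\Bigl[\prod_{m\le k}Y_n(it_m)^\rho\one_{\B_n(t_m)}\Bigm|\F_j\Bigr]\ll\prod_{m\le k}\frac{Y_j(it_m)^\gamma}{e^{r}r^{1-\varepsilon}}\min\Bigl(1,\frac{1+v_m}{\sqrt r}\Bigr). \]
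\end{lemma}

\begin{proof}
Condition on $\F_j$ and put $X_l^{(m)}=U_{j+l}(t_m)-U_j(t_m)$. By \eqref{reg},
\[ Y_n(it_m)^\rho\ll Y_j(it_m)^\gamma\,e^{-\gamma X_r^{(m)}}e^{-(\rho-\gamma)(v_m+X_r^{(m)})}. \]
Also $\B_n(t_m)$ implies $v_m+C+X_l^{(m)}\ge0$ for all $l\le r$, where $C\ge0$ is a constant.

Let $Q$ have density proportional to $\prod_me^{-\gamma X_r^{(m)}}$. Since $T_n\le e^{4Aj}$, the second sum in \eqref{primes} is $O(e^{-l})$ for the block $\cP_{j+l}$ and $h=t_m-t_{m'}$, $m\ne m'$. So Euler Product Result \ref{EP} shows that the normalising constant is $\asymp e^{-kr}$. It also shows that, under $Q$, the vector of $l$th steps of the $k$ walks has mean $O(e^{-l})$ and covariance matrix $\frac{\alpha^2}2\mathrm{Id}+O(e^{-l})$.

For integers $h_m\ge0$, let $E$ be the event that, for every $m$, the walk $v_m+C+X_l^{(m)}$ stays non-negative and ends in $[h_m,h_m+1)$. We claim that
\begin{equation}\label{joint}
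Q(E)\ll\prod_{m\le k}\frac{1+h_m}{r^{1-\varepsilon}}\min\Bigl(1,\frac{1+v_m}{\sqrt r}\Bigr).
\end{equation}
The lemma follows on summing against $\prod_me^{-(\rho-\gamma)h_m}$.

The right side of \eqref{joint} is at least $r^{-2k}$. So we may take $r$ large and ignore errors $O(r^{-2k})$. Let $r_0=\lceil r^\varepsilon\rceil$. Outside an event of probability $O(e^{-cr_0})$ we have $|X_{r_0}^{(m)}|\le r_0$ for all $m$. Condition on such values of the first $r_0$ steps. Then $E$ is a convex set in the remaining $k(r-r_0)$ steps.

Each prime contributes a vector of length $O(p^{-1/2})$ to these steps. By Probability Result \ref{Bent}, we may replace them by Gaussians with the same means and covariances, with error $O(r^{1/4}y_j^{-1/2})$. This is negligible, as $r\le3j$. The relative entropy of these Gaussians with respect to independent centred Gaussians of variance $\alpha^2/2$ is $\ll\sum_{l>r_0}e^{-2l}$. By Pinsker's inequality we may pass to the latter with error $O(e^{-r_0})$. The $k$ walks are now independent and start from heights at most $v_m+C+r_0$. Probability Result \ref{walk}(b) gives \eqref{joint}.
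\end{proof}

For $n\ge4$, let $J$ be the power of two in $[n/4,n/2)$. Define an $\F_n$-measurable measure on $[-T_n,T_n]$ by
\[ d\mu_n(t)=e^nY_n(it)^\rho\one_{\B_n(t)}\,dt. \]
We control how far it is spread out, at long and short range respectively, through
\begin{align*}
\mathcal D_n&=\mu_n^{\otimes k}\bigl\{(t_1,\dots,t_k):|t_m-t_{m'}|\ge e^{-J}\text{ for }m\ne m'\bigr\},\\
\mathcal E_n&=\iint_{|t-t'|\le2e^{-J}}\log^\kappa\bigl(e+e^n|t-t'|\bigr)\,d\mu_n(t)\,d\mu_n(t').
\end{align*}

\begin{lemma}\label{Lenergy}
For a sufficiently large fixed $k$ there is $\eta>0$ such that, almost surely,
\[ n^{\rho-1}\mathcal D_n^{1/k}\ll n^{-\eta}\qquad\text{and}\qquad\sum_n\mathcal E_n<\infty. \]
\end{lemma}

\begin{proof}
Put $Z_J=e^J\int_{|t|\le T_{4J}}Y_J(it)^\gamma\one_{\B_J(t)}\,dt$. By \eqref{mass} and Borel--Cantelli, almost surely $Z_J\le J^{\delta+\varepsilon}$ for all large powers of two $J$. Lemma \ref{Lmany} gives
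\[ \E[\mathcal D_n\mid\F_J]\ll(n^{-1+\varepsilon}Z_J)^k. \]
By Markov's inequality and Borel--Cantelli, almost surely $\mathcal D_n\le n^2\,\E[\mathcal D_n\mid\F_J]$ for all large $n$. Hence
\[ n^{\rho-1}\mathcal D_n^{1/k}\ll n^{\rho-2+\delta+2\varepsilon+2/k}. \]
The exponent is negative when $\varepsilon$ is small and $k$ is large.

Next consider the pairs in $\mathcal E_n$ with $e^{-j}<|t-t'|\le e^{1-j}$, where $J\le j<n$, and put $r=n-j$. On $\B_j(t)$ we have $Y_j^\gamma(1+\log(K/Y_j))\ll Y_j^{3\gamma/4}$ at $it$. By Lemma \ref{Lmany} with two points, the inequality $2uv\le u^2+v^2$, and \eqref{one}, the expected contribution of these pairs is
\[ \ll r^{\kappa-3+2\varepsilon}\,e^j\int_\R\E\bigl[Y_j(it)^{3\gamma/2};\,\B_j(t)\bigr]\,dt\ll\frac{r^{\kappa-3+2\varepsilon}}{n\psi(n)}. \]
For small $\varepsilon$ this is summable in $r$, because $\kappa<2$. The pairs with $|t-t'|\le e^{1-n}$ contribute $O(1/(n\psi(n)))$, by \eqref{one} with $q=2\rho$. Thus $\sum_n\E\mathcal E_n<\infty$.
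\end{proof}

\subsection{Completing the proof of Proposition \ref{Pblock}}
By Proposition \ref{Pbarrier}, we may work on the event that $\B_n(t)$ holds for all $n$ and $t$, with $K$ fixed. Take $k,\eta$ from Lemma \ref{Lenergy}, and fix $q>\max(2\rho,\rho/\eta)$.

Condition on $\F_n$. For $E\subset[-T_n,T_n]$, let $\Delta_n^E$ be the integral defining $\Delta_n$ restricted to $E$, and put
\[ N(E)=\Phi(n)^{-1}\,\E\bigl[\|\Delta_n^E\|_\infty^q\bigm|\F_n\bigr]^{1/q}. \]
This is subadditive on disjoint sets. Suppose that $E$ lies in an interval of length $e^{r-n}$, with $1\le r\ll n$. Apply Lemma \ref{Lblock}(a) with $a(t)=\one_E(t)F_n(it)/((1/2+it)\Phi(n))$. As $\|a\|_\rho^\rho=e^{n(\rho-1)}\mu_n(E)$, we get
\begin{equation}\label{piece}
N(E)\ll\bigl(r^{\rho-1}\mu_n(E)\bigr)^{1/\rho}.
\end{equation}

Choose $k-1$ intervals of length $2e^{-J}$ so as to minimise the mass of their complement $E^*$. Integrating over $t_k,\dots,t_1$ in turn shows that $\mathcal D_n\ge\mu_n(E^*)^k$. So \eqref{piece}, with $r\asymp n$, gives
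\[ N(E^*)\ll\bigl(n^{\rho-1}\mathcal D_n^{1/k}\bigr)^{1/\rho}. \]

Shorten the chosen intervals so that they are disjoint and have the same union. Let $I$ be one of them, and let $t_0$ be a median of $\mu_n$ on $I$. Partition $I$ into
\begin{align*}
E_0&=\{t\in I:|t-t_0|\le e^{1-n}\},\\
E_l&=\{t\in I:e^{2^{l-1}-n}<|t-t_0|\le e^{2^l-n}\}\qquad(l\ge1).
\end{align*}
These sets are empty unless $2^l\ll n$. Let $l\ge1$ and $t\in E_l$. The part of $I$ on the other side of $t_0$ has mass at least $\mu_n(E_l)/2$, and its distance from $t$ is at least $e^{2^{l-1}-n}$. It follows that
\[ \mu_n(E_l)^2\ll2^{-l\kappa}\mathcal E_n, \]
and this also holds trivially for $l=0$. Since $\kappa>2\rho-2$, \eqref{piece} with $r=2^l+1$ gives
\[ N(I)\ll\mathcal E_n^{1/(2\rho)}\sum_{l\ge0}2^{l(\rho-1-\kappa/2)/\rho}\ll\mathcal E_n^{1/(2\rho)}. \]

Combining the pieces and using Lemma \ref{Lenergy}, we find that almost surely on our event,
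\[ \sum_{n\ge4}\E\Bigl[\frac{\|\Delta_n\|_\infty^q}{\Phi(n)^q}\Bigm|\F_n\Bigr]\ll\sum_{n\ge4}\bigl(n^{-\eta q/\rho}+\mathcal E_n^{q/(2\rho)}\bigr)<\infty. \]
L\'evy's conditional Borel--Cantelli lemma now gives $\|\Delta_n\|_\infty=o(\Phi(n))$. This proves Proposition \ref{Pblock}, and with it Theorem \ref{T1}. \qed

\section{Lower bound}

We no longer assume \eqref{reg}. The main step is a converse to Proposition \ref{Pbarrier}.

\begin{proposition}\label{Phit}
If $\sum1/(n\psi(n))=\infty$, then with positive probability
\[ \limsup_{n\to\infty}\ \sup_{t\in\R}Y_n(it)>0. \]
\end{proposition}

\subsection{The second moment of the stopped mass}
Let $W_j(t)=|F_j(it)|^\gamma/\E|F_j(it)|^\gamma$. This is a martingale in $j$, and we let $Q_t$ be the measure with density $W_j(t)$ on $\F_j$. Under $Q_t$ the steps of $U_j(t)$ are regular, with means $-\nu+O(e^{-j})$ and variances $\alpha^2/2+O(e^{-j})$.

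For a parameter $\Lambda>0$, put
\[ w(t)=\frac1{\Lambda\jt^\gamma},\qquad V_j(t)=U_j(t)+\log\jt+\frac{\log\Lambda}\gamma. \]
By Euler Product Result \ref{EP} and \eqref{params},
\begin{equation}\label{WV}
e^{-j}W_j(t)\asymp e^{-\gamma U_j(t)},\qquad e^{-j}w(t)W_j(t)\asymp e^{-\gamma V_j(t)}.
\end{equation}

\begin{lemma}\label{Lstop}
Let $j_0\ge1$, and let $\mathcal A\subset[0,\exp(4B^4j_0)]$ be an $\F_{j_0}$-measurable random set. Put $\tau(t)=\min\{j\ge j_0:V_j(t)<0\}$ and
\[ M_j=\int_{\mathcal A}w(t)W_{j\wedge\tau(t)}(t)\,dt\qquad(j\ge j_0). \]
Then $\E[M_n^2\mid\F_{j_0}]\le M_{j_0}^2+O(M_{j_0})$, uniformly in $\Lambda$, $j_0$ and $n\ge j_0$.
\end{lemma}

\begin{proof}
The sequence $M_j$ is a martingale. By Lemma \ref{Lblock}(b) and \eqref{WV},
\[ \var(M_{j+1}\mid\F_j)\ll e^{-j}\int_{\mathcal A}w^2W_j^2\one_{\tau>j}\,dt\ll\int_{\mathcal A}wW_je^{-\gamma V_j}\one_{\tau>j}\,dt. \]
Given $\F_{j_0}$, the right side has expectation
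\[ \int_{\mathcal A}w(t)W_{j_0}(t)\,\E_{Q_t}\bigl[e^{-\gamma V_j(t)};\,\tau(t)>j\bigm|\F_{j_0}\bigr]\,dt. \]
Sum over $j$ using Probability Result \ref{walk}(a).
\end{proof}

\subsection{The mass near the barrier}
Let $s_N=\sqrt N$ if $\alpha\le2$ and $s_N=N$ if $\alpha>2$. We look for peaks in the set
\[ \mathcal T_N=\begin{cases}[0,1],&\alpha<2,\\ [\exp(B^4s_N),\exp(2B^4s_N)],&\alpha\ge2.\end{cases} \]

\begin{ha}[Montgomery and Vaughan {\cite[Corollary 3]{MV}}]\label{MVT}
If $\sum|a_m|$ and $\sum m|a_m|^2$ converge, and $I$ is an interval of length $T$, then
\[ \int_I\Bigl|\sum_ma_mm^{-it}\Bigr|^2dt=\sum_m|a_m|^2(T+O(m)). \]
\end{ha}

\begin{lemma}\label{Lstart}
There are $c,C>0$, depending only on $g$, such that for every large $N$, with probability at least $c$,
\begin{equation}\label{start}
\int_{\mathcal T_N}\jt^{-\gamma}W_N(t)\one_{U_N(t)\le C\sqrt N}\,dt\ge cN^b.
\end{equation}
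\end{lemma}

\begin{proof}
First let $\alpha\ge2$, so that $\gamma=1$ and $\int_{\mathcal T_N}dt/\jt\asymp s_N=N^b$. Put $j_0=\lfloor s_N\rfloor$. By Euler Product Result \ref{EP},
\[ \E[W_{j_0}(t)W_{j_0}(t+h)]\asymp\Bigl|\exp\Bigl(\sum_{p\le y_{j_0}}\frac{|g(p)|^2}{4p^{1+ih}}\Bigr)\Bigr|^2. \]
The exponential is a Dirichlet series $\sum a_mm^{-ih}$ with multiplicative coefficients. Taking Euler products gives $\sum|a_m|^2\ll1$ and $\sum m|a_m|^2\ll\exp(B^4j_0)$. By Harmonic Analysis Result \ref{MVT}, its mean square is bounded on every interval of length at least $\exp(B^4s_N)$. Splitting $\mathcal T_N$ dyadically, we obtain
\begin{equation}\label{second}
\E\Bigl(\int_{\mathcal T_N}\frac{W_{j_0}(t)}{\jt}\,dt\Bigr)^2\ll s_N^2.
\end{equation}

If $\alpha>2$, then $j_0=N$ and $Q_t(U_N(t)\le0)\ge1/2$. The integral in \eqref{start} thus has mean $\gg N$ and second moment $\ll N^2$. The Paley--Zygmund inequality gives the result.

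If $\alpha=2$, apply Lemma \ref{Lstop} with $\Lambda=\sqrt N$ and $\mathcal A=\mathcal T_N$. With \eqref{second}, it gives $\E M_N^2\ll1$. By Kolmogorov's inequality, $\max_{j\le N}|U_j(t)|\le4\sqrt N$ with $Q_t$-probability at least $1/2$. This forces $\tau(t)>N$, since $B\ge\alpha=2$ and so $\log\jt\ge16\sqrt N$. Hence
\[ \int_{\mathcal T_N}w(t)W_N(t)\one_{\tau(t)>N}\one_{U_N(t)\le4\sqrt N}\,dt \]
has mean $\gg1$ and is at most $M_N$. We again conclude by Paley--Zygmund.

Finally let $\alpha<2$. We use a truncated derivative martingale, a device from the theory of branching random walks (see \cite{AS}). Put
\[ X_j(t)=1+U_j(t)-\E_{Q_t}U_j(t)=U_j(t)+O(1),\qquad \sigma(t)=\min\{j:X_j(t)<0\}. \]
Since $X_j(t)$ is a $Q_t$-martingale, $D_j=\int_0^1X_{j\wedge\sigma}W_{j\wedge\sigma}\,dt$ is a $\p$-martingale. We have $D_0=1$, and $D_1$ is bounded. For $j\ge1$, Lemma \ref{Lblock}(b) and \eqref{WV} give
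\[ \var(D_{j+1}\mid\F_j)\ll e^{-j}\int_0^1(1+X_j)^2W_j^2\one_{\sigma>j}\,dt\ll\int_0^1W_je^{-\gamma X_j/2}\one_{\sigma>j}\,dt. \]
So $\E D_N^2\ll1$ by Probability Result \ref{walk}(a). As $\E D_N=1$, Cauchy--Schwarz gives $\p(D_N\ge1/2)\ge c_0$ for some $c_0>0$.

The stopped points contribute negatively, so $D_N\le\int_0^1X_NW_N\one_{\sigma>N}\,dt$. The part of this integral where $X_N>C_0\sqrt N$ has expectation at most
\[ \sup_t\frac{\E_{Q_t}X_{N\wedge\sigma}^2}{C_0\sqrt N}\ll\sup_t\frac{1+\sum_{j<N}Q_t(\sigma>j)}{C_0\sqrt N}\ll\frac1{C_0}, \]
by Probability Result \ref{walk}(b). For large $C_0$ it exceeds $1/4$ with probability at most $c_0/2$. With probability at least $c_0/2$ we therefore have
\[ \int_0^1W_N\one_{X_N\le C_0\sqrt N}\,dt\ge\frac1{4C_0\sqrt N}, \]
which implies \eqref{start}.
\end{proof}

\subsection{Reaching the barrier infinitely often}
\begin{proof}[Proof of Proposition \ref{Phit}]
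Let $R$ be a large integer, chosen below, and let $N$ run through the large powers of $R$. Then $\sum_N1/\psi(RN)=\infty$. We keep only those $N$ with $\psi(RN)\le N$. The others contribute a convergent series, so the sum still diverges.

Apply Lemma \ref{Lstop} with
\[ j_0=N,\qquad\Lambda=N^b\psi(RN),\qquad\mathcal A=\{t\in\mathcal T_N:U_N(t)\le C\sqrt N\}. \]
On the event $E_N$ that \eqref{start} holds, we have $M_N\ge c/\psi(RN)$. For $t\in\mathcal A$ we have $V_N(t)\le C's_N$, with $C'$ independent of $R$. The walk has drift $-\nu$, and $\nu>0$ when $s_N=N$. By the Berry--Esseen theorem we can therefore fix $R$ so that
\[ Q_t(\tau(t)\le RN\mid\F_N)\ge Q_t(V_{RN}(t)<0\mid\F_N)\ge1/4\qquad(t\in\mathcal A). \]
Hence the variable
\[ H_N=\int_{\mathcal A}w(t)W_{\tau(t)}(t)\one_{\tau(t)\le RN}\,dt \]
satisfies $\E[H_N\mid\F_N]\ge M_N/4$ and $0\le H_N\le M_{RN}$. Lemma \ref{Lstop} and Cauchy--Schwarz give
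\[ \p(H_N>0\mid\F_N)\gg\min(1,M_N)\gg\frac{\one_{E_N}}{\psi(RN)}. \]

Since $\p(E_N)\ge c$, each partial sum of $\sum_N\one_{E_N}/\psi(RN)$ is at least $c/2$ times the corresponding partial sum of $\sum_N1/\psi(RN)$, with probability at least $c/2$. So the first series diverges with probability at least $c/2$. As $H_N$ is $\F_{RN}$-measurable, L\'evy's Borel--Cantelli lemma shows that $H_N>0$ infinitely often, with probability at least $c/2$.

If $H_N>0$, then $V_n(t)<0$ for some $t$ and some $n\in[N,RN]$. Since $\phi(n)\le R\Lambda$, this gives
\[ Y_n(it)=e^{-V_n(t)}\bigl(\Lambda/\phi(n)\bigr)^{1/\gamma}\ge R^{-1/\gamma}.\qedhere \]
\end{proof}

\subsection{Completing the proof of Theorem \ref{T2}}
Let $\psi_0(v)=\psi(2v)$, and let $\Phi_0$ be the corresponding function $\Phi$. Put
\[ \omega(n)=1+\sum_{j\le n}\frac1{j\psi_0(j)},\qquad
m_n(\sigma)=\sup_{t\in\R}\frac{|F_n(\sigma+it)|}{|1/2+\sigma+it|\,e^n\Phi_0(n)}. \]
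Then $\omega(n)\to\infty$. By the Abel--Dini theorem, Proposition \ref{Phit} applies to $\psi_0\omega$ and Proposition \ref{Pbarrier} applies to $\psi_0\omega^{3/2}$. So with positive probability there are infinitely many $n$ for which
\[ m_n(0)\gg\omega(n)^{1/\gamma}\qquad\text{and}\qquad m_n(-1/L_n)\ll\omega(n)^{3/(2\gamma)}. \]
Hadamard's three lines theorem gives $m_n(0)^2\le m_n(-1/L_n)\,m_n(1/L_n)$. Thus, with some probability $\pi_0>0$, infinitely many $n$ satisfy
\begin{equation}\label{right}
m_n(1/L_n)>\omega(n)^{1/(4\gamma)}.
\end{equation}

We now pass to the full Dirichlet series. Theorem \ref{T1} gives, almost surely,
\begin{equation}\label{crude}
S(x)\ll\sqrt x(\log2x)^\beta\qquad(x\ge1).
\end{equation}
Hence $F(z)=\sum_mg(m)f(m)m^{-1/2-z}$ converges for $\Re z>0$, and
\begin{equation}\label{mellin}
\frac{F(z)}{1/2+z}=\int_0^\infty S(e^u)e^{-u/2-zu}\,du.
\end{equation}
For each such $z$, the $L^2$-bounded martingale $F_n(z)$ converges almost surely to $F(z)$. If $\Re z=1/L_n$, then $\log|F(z)/F_n(z)|$ is independent of $\F_n$. It has mean zero and variance $\ll\sum_{p>y_n}p^{-1-2/L_n}\ll1$.

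Given $n_1$, stop at the first $n\ge n_1$ satisfying \eqref{right}, if there is one. Take the first rational $t$, in a fixed enumeration, that witnesses it. By Chebyshev's inequality, $|F(z)|\gg|F_n(z)|$ at $z=1/L_n+it$ with conditional probability at least $1/2$. Letting $n_1\to\infty$, we see that
\begin{equation}\label{large}
\limsup_{n\to\infty}\ \sup_{t\in\mathbb Q}\frac{|F(1/L_n+it)|}{\jt\,e^n\Phi_0(n)}=\infty
\end{equation}
with probability at least $\pi_0/2$. By \eqref{H1}, each Euler factor is bounded above and away from zero on $\Re z\ge0$. So \eqref{large} is a tail event, and it holds almost surely.

Take any $f$ satisfying \eqref{crude} and \eqref{large}, and suppose that $S(x)\ll\sqrt x\,\Phi(\log_2x)$ for large $x$. Since $\psi(v)\le\psi_0(n)$ for $v\le2n$, we have
\[ |S(e^u)|e^{-u/2}\ll\Phi_0(n)(1+ue^{-n})^{\beta-1}\qquad(0\le u\le e^{2n}). \]
When $\Re z=1/L_n$, this range contributes $O(e^n\Phi_0(n))$ to \eqref{mellin}. By \eqref{crude}, the range $u>e^{2n}$ contributes $o(1)$. Both bounds are uniform in $\Im z$, which contradicts \eqref{large}. This proves Theorem \ref{T2}. \qed

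\begin{thebibliography}{99}
\bibitem{AS} E. A\"id\'ekon and Z. Shi, \emph{The Seneta--Heyde scaling for the branching random walk}, Ann. Probab. 42 (2014), 959--993.
\bibitem{Atherfold} C. Atherfold, \emph{Two almost sure upper bounds for sums of random multiplicative functions}, arXiv:2611.24847.
\bibitem{Bentkus} V. Bentkus, \emph{A Lyapunov-type bound in $\R^d$}, Teor. Veroyatnost. i Primenen. 49 (2004), 400--410.
\bibitem{Caich} R. Caich, \emph{Almost sure upper bound for random multiplicative functions}, arXiv:2304.00943.
\bibitem{DPC} B. Durkan and A. Pearce-Crump, \emph{A sharp almost sure upper bound for partial sums of random multiplicative functions}, arXiv:2607.29429.
\bibitem{Gerspach} M. Gerspach, \emph{Low pseudomoments of the Riemann zeta function and its powers}, Int. Math. Res. Not. (2022); arXiv:1909.10224.
\bibitem{GouXu} H. Gou and M. W. Xu, \emph{Large fluctuations of extended Rademacher random multiplicative functions}, arXiv:2609.12940.
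\bibitem{GHS} A. Granville, A. J. Harper and K. Soundararajan, \emph{A new proof of Hal\'asz's theorem, and its consequences}, Compos. Math. 155 (2019), 126--163.
\bibitem{Halasz} G. Hal\'asz, \emph{On random multiplicative functions}, Hubert Delange colloquium, Publ. Math. Orsay 83 (1983), 74--96.
\bibitem{Hamdan} J. Hamdan, \emph{Partial sums of random multiplicative functions with supercritical divisor twists}, arXiv:2604.05563.
\bibitem{Hardy} S. Hardy, \emph{Almost sure bounds for a weighted Steinhaus random multiplicative function}, J. London Math. Soc. 110 (2024); arXiv:2307.00499.
\bibitem{HarperLow} A. J. Harper, \emph{Moments of random multiplicative functions, I: Low moments, better than squareroot cancellation, and critical multiplicative chaos}, Forum Math. Pi 8 (2020), e1.
\bibitem{HarperAS} A. J. Harper, \emph{Almost sure large fluctuations of random multiplicative functions}, Int. Math. Res. Not. (2023); arXiv:2012.15809.
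\bibitem{Hu} Y. Hu, \emph{The almost sure limits of the minimal position and the additive martingale in a branching random walk}, J. Theoret. Probab. 28 (2015); arXiv:1211.5309.
\bibitem{LTW} Y.-K. Lau, G. Tenenbaum and J. Wu, \emph{On mean values of random multiplicative functions}, Proc. Amer. Math. Soc. 141 (2013), 409--420.
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) 8 (1974), 73--82.
\bibitem{Pisier} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, in Probability and Analysis, Lecture Notes in Math. 1206, Springer, 1986, 167--241.
\bibitem{Verreault} W. Verreault, \emph{Almost sure upper bound for sums of random multiplicative functions and critical chaos}, arXiv:2608.21354.
\end{thebibliography}

\end{document}
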